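\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CO}{\mathcal O}
\newcommand{\CA}{\mathcal A}
\newcommand{\CL}{\mathcal L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
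\newcommand{\fl}{\mathfrak l}
\newcommand{\one}{\mathbf 1}

\title[Hilbert's tenth problem over anticyclotomic towers]
{Hilbert's tenth problem over anticyclotomic $\Z_p$-extensions of CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $K$ be a CM field of degree at least six, and let $p$ be an odd
prime that splits completely in $K$. We prove that Hilbert's tenth
problem has a negative answer over the anticyclotomic $\Z_p$-extension
of $K$ attached to any prime above $p$ of the maximal real subfield.
The unknowns range over the whole field. The proof uses an elliptic
curve of unbounded rank in the tower. Its points transfer the Frobenius
maps at unramified $p$-adic primes to the set of places above a totally
split prime. This makes two independent translations of that set
diophantine, and the halting problem is then encoded by tilings. The
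conclusion also holds for every subfield of finite index.
\end{abstract}
\maketitle

\section{Introduction}
Let $L$ be an algebraic extension of $\Q$. \emph{Hilbert's tenth problem
over $L$} asks for an algorithm that decides whether a given polynomial
with integer coefficients has a zero with coordinates in $L$. Negative
answers are obtained by constructing sets of the following kind.

\begin{definition}
A subset of $L^d$ is \emph{diophantine over $L$} if it is a coordinate
projection of the set of $L$-solutions of finitely many polynomial
equations with coefficients in $L$.
\end{definition}

For number fields, the problem has recently been settled in a series of
preprints. OpenAI \cite{OAI} proved undecidability over $\Q$. Bhargava
and Burungale proved that $\Z$ is diophantine over $\Q$ \cite{BBa} and
then over every number field \cite{BBb}; these papers also refer to
independent manuscripts by other authors. In infinite degree the answer
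depends on the field. It is positive over $\overline\Q$, and one can
make it negative by adjoining to $\Q$ the square roots of a
noncomputable set of primes. We study $\Z_p$-extensions of number
fields. To our knowledge, the answer was not known over any such field.

Fix a CM field $K$ with maximal real subfield $F$, an odd prime $p$,
and a prime $\fp$ of $F$ that is unramified in $K$ and satisfies
$F_\fp=\Q_p$. The union of the ring class fields of $K$ of $\fp$-power
conductor contains a unique $\Z_p$-extension $L$ of $K$. We call it the
\emph{$\fp$-anticyclotomic $\Z_p$-extension}.

\begin{theorem}\label{main}
Suppose that at least two primes of $F$ above $p$, other than $\fp$,
split in $K$. Then Hilbert's tenth problem over $L$ has a negative
answer.
\end{theorem}

The hypotheses hold for every $\fp\mid p$ if $[K:\Q]\ge6$ and $p$ splits
completely in $K$. An example is $K=\Q(\zeta_7)$ with $p=29$.

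Choose two primes of $F$ as in the theorem, and primes $\fq_1,\fq_2$ of
$K$ above them. These are unramified in $L$. Let
$\sigma_1,\sigma_2\in\Gamma=\Gal(L/K)$ be their Frobenius elements. If a
prime $\fr$ of $K$ splits completely in $L$, the places of $L$ above
$\fr$ form a principal homogeneous space $X$ under $\Gamma\simeq\Z_p$.
We represent a clopen subset of $X$ by the elements of $L$ that reduce
to its characteristic function. A tiling argument
(Proposition~\ref{tiling}) reduces Theorem~\ref{main} to the following
statement.

\begin{theorem}\label{shifts}
Under the hypotheses of Theorem~\ref{main}, there is a prime $\fr$ of
$K$, split completely in $L$, such that the relations $U'=\sigma_1U$ and
$U'=\sigma_2U$ between clopen subsets of $X$ are diophantine over $L$.
\end{theorem}

The full first-order theory of $L$ is already known to be undecidable.
Indeed, $\CO_L$ is definable in $L$ by Videla \cite{Vid}, and $\Z$ is
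definable in $\CO_L$ by Mazur, Rubin and Shlapentokh \cite{MRSa}. Both
definitions use universal quantifiers. There are also existential
undecidability results for rings of integers of infinite degree
\cite{Shl,MRSb}. They assume that an abelian variety keeps its rank in
the extension, and they do not give undecidability of the fraction field.
The arguments of \cite{OAI,BBa,BBb} use a Mordell--Weil group of rank
one and a height estimate over a fixed number field. We use none of
these results. Our elliptic curve has \emph{unbounded} rank in $L$, and
no height estimate occurs.

The proof has three parts. First, $\sigma_i$ is given by polynomials
modulo any fixed power of $\fq_i$ (Lemma~\ref{frobenius}). Second, for a
suitable elliptic curve $E$, the reduction of a point modulo a large
power of $\fq_i$ determines its class in $E(L)/pE(L)$ up to a finite
error (Proposition~\ref{rigidity}). Third, every locally constant
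function $X\to\F_p$ is obtained by reducing a point of $E(L)$ at the
places above $\fr$ (Proposition~\ref{surjective}). A congruence between
two points at $\fq_i$ can therefore certify a translation of $X$. The
main arithmetic input is the work on CM points of Cornut--Vatsal
\cite{CV}, Yuan--Zhang--Zhang \cite{YZZ} and Nekov\'a\v r \cite{Nek}.

The semilocal rings that we need come from Poonen \cite{Poo} and
Dittmann \cite{Dit}, and we isolate a single prime as in
\cite[Lemmas~3.2 and~3.3]{Hu}. The encoding of computations by tilings
goes back to Wang \cite{Wang} and Berger \cite{Ber}. The choice of $\fr$
follows the usual construction of Kolyvagin primes \cite[Section~9]{Gro}.
In positive characteristic, Frobenius is a familiar source of
undecidability; see \cite{Phe}. The new step here is the transfer of a
local Frobenius map to the places above a different prime.

We obtain the following consequence.

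\begin{corollary}\label{subfields}
Under the hypotheses of Theorem~\ref{main}, Hilbert's tenth problem has
a negative answer over every subfield $L_0\subseteq L$ with
$[L:L_0]<\infty$. Moreover, for every odd prime $p$, it has a negative
answer over some $\Z_p$-extension of a sextic number field.
\end{corollary}

\section{Algebraic and diophantine preliminaries}
The data $K,F,p,\fp,\fq_1,\fq_2$ are fixed throughout. We write
$\Gamma_n=\Gamma^{p^n}$ and $K_n=L^{\Gamma_n}$. We also fix a complex
conjugation $\tau\in\Gal(\overline\Q/F)$. It restricts to the nontrivial
automorphism of $K/F$.

\subsection{The anticyclotomic tower}
Let $K[\fp^\infty]$ be the union of the ring class fields of the orders
$\CO_F+\fp^n\CO_K$. It is Galois over $F$, and it is abelian over $K$
and unramified outside $\fp$. Put
$\mathcal U=(\CO_K\otimes_{\CO_F}\CO_{F_\fp})^\times$. The reciprocity
map
\begin{equation}\label{cft}
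 \mathcal U/\CO_{F_\fp}^\times\longrightarrow\Gal(K[\fp^\infty]/K)
\end{equation}
has finite cokernel. Its kernel is finite because
$[\CO_K^\times:\CO_F^\times]$ is finite. Since $F_\fp=\Q_p$, both groups
in \eqref{cft} are products of $\Z_p$ and a finite group. The field $L$
is the fixed field of the torsion subgroup of the second one. In
particular, $L/F$ is Galois.

\begin{lemma}\label{tower}
\leavevmode
\begin{enumerate}
\item If $\fr_0\nmid p$ is a prime of $F$ inert in $K$, then
$\fr_0\CO_K$ splits completely in $L$.
\item If $\sigma_1^a\sigma_2^b=1$ with $a,b\in\Z$, then $a=b=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The image of the id\`eles of $F$ in $\Gal(K[\fp^\infty]/K)$ is a
quotient of the class group of $F$. Their image in $\Gamma$ is therefore
trivial, which proves (1).

For (2), choose $h\ge1$ such that $(\fq_1^a\fq_2^b)^h=\alpha\CO_K$ is
principal. By global reciprocity, $\alpha\in\mathcal U$ has trivial
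image in $\Gamma$. The kernel of $\mathcal U\to\Gamma$ contains
$\CO_{F_\fp}^\times$ with finite index. Hence some positive power of
$\alpha$ lies in $K\cap F_\fp=F$, the intersection being taken in
$K\otimes_FF_\fp$. Thus $\fq_1^a\fq_2^b$ is fixed by $\tau$. The primes
$\fq_1,\tau\fq_1,\fq_2,\tau\fq_2$ are distinct, so $a=b=0$.
\end{proof}

\subsection{Iwasawa modules}
Put $\Lambda=\Z_p[[\Gamma]]\simeq\Z_p[[T]]$ and
$\Omega=\Lambda/p\Lambda\simeq\F_p[[T]]$. Let $B$ be a discrete
$p$-primary $\Gamma$-module, with Pontryagin dual $B^\vee$. We say that
$B$ is \emph{cofinitely generated} if $B^\vee$ is finitely generated
over $\Lambda$. Its \emph{corank} is then the $\Lambda$-rank of
$B^\vee$. Corank is additive in exact sequences.

Since $\Omega$ is a discrete valuation ring, every proper submodule of
$\Omega^\vee$ is finite. Every nonzero submodule contains
$(\Omega^\vee)^\Gamma$, which has order $p$.

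\begin{lemma}\label{modules}
Let $B$ be cofinitely generated.
\begin{enumerate}
\item If $B$ has corank zero, then $(p^\mu B)[p]$ is finite for some
$\mu\ge0$, and the integers $d$ for which $(\Q_p/\Z_p)^d$ embeds in $B$
are bounded.
\item If $B$ is divisible of corank one, then
$\bigcap_{i\ge0}T^i(B[p])\simeq\Omega^\vee$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $B^\vee$ is a torsion module, then $p^\mu B^\vee$ is finitely
generated over $\Z_p$ for large $\mu$, by the structure theorem
\cite[Chapter~13]{Was}. This module is dual to $p^\mu B$, and every
divisible subgroup of $B$ lies in $p^\mu B$. This gives (1).

In (2), the module $B^\vee$ has no $p$-torsion. Its localization at
$p\Lambda$ is therefore free of rank one. Hence
$B[p]^\vee=B^\vee/pB^\vee$ has rank one over $\Omega$, and $B[p]$ is the
direct sum of $\Omega^\vee$ and a finite module.
\end{proof}

\subsection{Removing parameters}
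\begin{lemma}\label{parameters}
Let $L_0$ be a subfield of $L$, and fix finitely many elements of $L_0$.
There is an algorithm that converts a positive existential sentence with
these elements as parameters into a polynomial with integer
coefficients. The polynomial has a zero over $L_0$ if and only if the
sentence holds in $L_0$.
\end{lemma}
\begin{proof}
Write $L_0$ as an increasing union of number fields $L_m$, $m\ge1$, with
the parameters in $L_1$. Suppose that an embedding $L_1\to L_0$ extends
to an embedding $L_m\to L_0$ for every $m$. By K\"onig's lemma it extends
to $L_0$, and the extension is an automorphism because $L_0$ is
algebraic. There are finitely many embeddings of $L_1$. We can thus fix
$m$ such that every embedding $L_m\to L_0$ agrees on $L_1$ with an
automorphism of $L_0$.

Write $L_m=\Q(\theta)$, and express the parameters as polynomials in
$\theta$ over $\Q$. Replace $\theta$ by an existentially quantified root
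of its minimal polynomial. Any choice of root moves the parameters by an
automorphism of $L_0$, so the truth value is unchanged.

Finally, choose a prime $\ell\nmid p[K:\Q]$. Then $2$ is not an $\ell$th
power in $L$. We may replace the conjunction of $f=0$ and $g=0$ by
$f^\ell-2g^\ell=0$, and their disjunction by $fg=0$.
\end{proof}

\section{Semilocal rings and Frobenius certificates}
For a prime $\fl$ of $K$, put
\[
 \CO_\fl=\{x\in L:v(x)\ge0\text{ for every place }v\mid\fl\text{ of }L\}.
\]
Each ring $\CO_\fl\cap K_n$ is a semilocal principal ideal domain. For a
quaternion algebra $A$ over $K$ and an extension $K'/K$, put
\[
 S_A(K')=\{\Trd(x):x\in A\otimes_KK',\ \Nrd(x)=1\},\qquad
 T_A(K')=S_A(K')-S_A(K').
\]

\begin{proposition}[{Dittmann \cite[Proposition~2.9]{Dit}}]\label{dittmann}
Let $K'$ be a finite extension of $K$; in particular $K'$ has no real
place. Then $T_A(K')$ is the set of elements of $K'$ that are integral at
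every place where $A\otimes_KK'$ ramifies.
\end{proposition}

\begin{lemma}\label{semilocal}
For every prime $\fl$ of $K$, the ring $\CO_\fl$ is diophantine over $L$.
\end{lemma}
\begin{proof}
Choose two further primes $\mathfrak s\ne\mathfrak t$ of $K$. Let $A$
and $A'$ be the quaternion algebras ramified exactly at
$\{\fl,\mathfrak s\}$ and $\{\fl,\mathfrak t\}$, respectively. All local
degrees of $K_n/K$ are odd. Proposition~\ref{dittmann} therefore gives
\[
 T_A(K_n)=\CO_\fl\cap\CO_{\mathfrak s}\cap K_n,\qquad
 T_{A'}(K_n)=\CO_\fl\cap\CO_{\mathfrak t}\cap K_n.
\]
Given $x\in\CO_\fl\cap K_n$, weak approximation provides
$y\in T_A(K_n)$ with $x-y\in\CO_{\mathfrak t}$. Hence the sum of the two
rings is $\CO_\fl\cap K_n$. Taking the union over $n$, we obtain
$\CO_\fl=T_A(L)+T_{A'}(L)$, which is diophantine.
\end{proof}

\begin{lemma}\label{frobenius}
Let $\fq$ be $\fq_1$ or $\fq_2$, with Frobenius element $\sigma$, and let
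$\pi\in K$ be a uniformizer at $\fq$. For every fixed $N\ge1$, the set
\[
 \{(x,x')\in\CO_\fq^2:x'\equiv\sigma x\pmod{\pi^N\CO_\fq}\}
\]
is diophantine over $L$.
\end{lemma}
\begin{proof}
Put $q=\#(\CO_K/\fq)$. We claim that $(x,x')$ belongs to the set if and
only if there are $t_0,\dots,t_{N-1}\in\CO_\fq$ with
\begin{equation}\label{teich}
 x\equiv\sum_{i<N}\pi^it_i^{q^N},\qquad
 x'\equiv\sum_{i<N}\pi^it_i^{q^{N+1}}\pmod{\pi^N\CO_\fq}.
\end{equation}
The prime $\fq$ is unramified in $L$, so $\CO_\fq/\pi\CO_\fq$ is a union
of finite products of finite fields. The $q$th power map on this ring is
surjective. Hence every $x\in\CO_\fq$ has an expansion as in the first
congruence.

As $L/K$ is abelian, $\sigma t\equiv t^q\pmod\pi$ for all $t\in\CO_\fq$.
Since $p\in\pi\CO_\fq$, a congruence $a\equiv b\pmod{\pi^i}$ with
$i\ge1$ implies $a^q\equiv b^q\pmod{\pi^{i+1}}$. It follows that
$\sigma(t^{q^N})\equiv t^{q^{N+1}}\pmod{\pi^N}$. Thus, for every
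expansion of $x$, the second sum in \eqref{teich} is congruent to
$\sigma x$. This proves the claim, and Lemma~\ref{semilocal} applies.
\end{proof}

Now let $\fr$ be a prime of $K$ that splits completely in $L$, with
residue field $k$. Let $X$ be the profinite set of places of $L$ above
$\fr$. Each $x\in\CO_\fr$ defines a locally constant function
$\bar x:X\to k$ by reduction. Every locally constant function arises in
this way, by the Chinese remainder theorem in the fields $K_n$.

\begin{lemma}\label{pointwise}
For every subset $Y\subseteq k^d$, the set of
$(x_1,\dots,x_d)\in\CO_\fr^d$ such that
$(\bar x_1(v),\dots,\bar x_d(v))\in Y$ for all $v\in X$ is diophantine
over $L$.
\end{lemma}
\begin{proof}
Since $k$ is finite, $Y$ is the zero set of a polynomial over $k$. Lift
it to a polynomial $g$ over $\CO_K$, and let $\varpi\in K$ be a
uniformizer at $\fr$. The condition is
$g(x_1,\dots,x_d)\in\varpi\CO_\fr$.
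\end{proof}

\begin{definition}
An element $u\in\CO_\fr$ \emph{represents} a clopen set $U\subseteq X$ if
$\bar u=\one_U$. A relation between clopen sets is \emph{diophantine} if
the set of all tuples representing its members is diophantine over $L$.
\end{definition}

By Lemma~\ref{pointwise}, equality and the Boolean operations are
diophantine. Any fixed clopen set can be used as a parameter.
Diophantine relations are closed under conjunction and under existential
quantification over clopen sets.

\section{A tiling principle}
We keep the notation $\fr$ and $X$. Every locally constant function on
$X$ is invariant under some $\Gamma_n$. By Lemma~\ref{tower}, the closed
subgroup generated by $\sigma_1$ is open in $\Gamma$. Fix one of its
orbits $Z\subseteq X$.

Nonemptiness of a clopen set is not a Boolean equation. In
\cite{Koe,Hu}, Brauer reciprocity is used to force a set of places to be
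nonempty. Here the oddness of $p$ is enough.

\begin{lemma}\label{nonempty}
A clopen set $U$ meets $Z$ if and only if there is a clopen set
$V\subseteq Z$ whose symmetric difference with $\sigma_1V$ contains
$Z\setminus U$.
\end{lemma}
\begin{proof}
Suppose that $V$ exists and $U\cap Z=\varnothing$. Then $\sigma_1$
exchanges $V$ and $Z\setminus V$, and so does every odd power of
$\sigma_1$. But $\sigma_1^{p^n}V=V$ for large $n$. This is impossible,
since $Z\ne\varnothing$.

Conversely, suppose that $U$ meets $Z$. For large $n$ there is a
continuous surjection $Z\to\Z/p^n\Z$ under which $\sigma_1$ acts by
adding $1$ and the fibre over $0$ lies in $U$. Let $V$ be the preimage
of $\{0,2,4,\dots,p^n-1\}$. The symmetric difference of $V$ and
$\sigma_1V$ contains all other fibres.
\end{proof}

We use deterministic Turing machines with tape cells $0,1,2,\dots$. They
start on a blank tape with the head at $0$, never move left from that
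cell, and remain stationary after entering the halting state. It is
undecidable whether such a machine halts.

Given a finite set of colours and a set of \emph{allowed} quadruples of
colours, call a colouring $c$ of $\Z^2$ \emph{valid} if
\[
 \bigl(c(x-1,y),\ c(x,y),\ c(x+1,y),\ c(x,y+1)\bigr)
\]
is allowed for all $x,y$. The next lemma is a standard construction. We
include the proof because we need this particular form.

\begin{lemma}\label{tiles}
From a machine $\mathsf M$ one can compute a finite set of colours,
including two distinct colours $*$ and $c_0$, and a set of allowed
quadruples, with the following properties.
\begin{enumerate}
\item Every quadruple with second entry $*$ is allowed.
\item If $\mathsf M$ halts, there is a valid colouring with
$c(0,0)=c_0$ that equals $*$ outside a finite set.
\item If there is a valid colouring with $c(0,0)=c_0$ that is periodic in
both coordinate directions, then $\mathsf M$ halts.
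\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{letter} is a tape symbol together with either a state, which
marks the head, or no state. The \emph{blank letter} is the blank symbol
with no state. The letter in a cell at time $y+1$ is a fixed function
$f$ of the letters at time $y$ in that cell and its two neighbours. Here
the cell $-1$ is given the blank letter.

A colour other than $*$ consists of a letter and a subset of four flags:
\emph{left}, \emph{right}, \emph{bottom}, \emph{top}. We impose the
following rules at each point whose colour is not $*$.
\begin{enumerate}
\item[(a)] If the point is not flagged right, its right neighbour is not
$*$, is not flagged left, and has the same bottom and top flags.
\item[(b)] If the point is not flagged top, its upper neighbour is not
$*$, is not flagged bottom, and has the same left and right flags. The
letter of the upper neighbour is obtained by applying $f$ to the letters
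of the point and its two horizontal neighbours. A neighbour is read as
blank if it is $*$ or lies on a side for which the point is flagged.
\item[(c)] A point flagged bottom carries the blank symbol. It carries
the initial state if it is flagged left, and no state otherwise.
\item[(d)] A point flagged right carries no state. A point flagged top
carries no state other than the halting state.
\end{enumerate}
Let $c_0$ be the blank symbol with the initial state and exactly the
flags left and bottom. Property (1) holds by construction.

If $\mathsf M$ has halted by time $h\ge1$, write its computation in the
rectangle $[0,h+1]\times[0,h]$. Flag the four sides and put $*$
elsewhere. This proves (2).

For (3), move right from the origin. By (a), no point flagged left is
reached before a point flagged right. Periodicity thus gives a least
$w\ge1$ such that $(w,0)$ is flagged right. Similarly, (b) gives a least
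$h\ge1$ such that $(0,h)$ is flagged top. By (a), (b) and induction on
$y\le h$, no point $(x,y)$ with $0\le x\le w$ has colour $*$. Such a
point is flagged left exactly when $x=0$, right exactly when $x=w$, and
top exactly when $y=h$.

We claim that row $y$ records the cells $0,\dots,w$ at time $y$, and that
up to this time the head has stayed to the left of $w$. For $y=0$ this
follows from (a) and (c). If it holds for some $y<h$, the cell $w+1$ is
still blank. By (b), row $y+1$ records time $y+1$. The head appears in
this row, and by (d) it is not at $w$. This proves the claim. By (d), the
state at time $h$ is the halting state.
\end{proof}

\begin{proposition}[Tiling principle]\label{tiling}
If the relations $U'=\sigma_1U$ and $U'=\sigma_2U$ are diophantine, then
Hilbert's tenth problem over $L$ has a negative answer.
\end{proposition}
\begin{proof}
Given $\mathsf M$, consider the assertion that $X$ has a partition into
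clopen sets $U_a$, indexed by the colours of Lemma~\ref{tiles}, such that
$U_{c_0}$ meets $Z$ and
\begin{equation}\label{rules}
 \sigma_1U_{a_1}\cap U_{a_2}\cap\sigma_1^{-1}U_{a_3}
 \cap\sigma_2^{-1}U_{a_4}=\varnothing
\end{equation}
whenever $(a_1,a_2,a_3,a_4)$ is not allowed. By the hypothesis and
Lemma~\ref{nonempty}, this is expressed by a positive existential
sentence computable from $\mathsf M$. The sentence is built from a fixed
finite list of diophantine relations, so its parameters do not depend on
$\mathsf M$.

Suppose that the assertion holds, and choose $v_0\in U_{c_0}$. Give
$(x,y)\in\Z^2$ the colour of $\sigma_1^x\sigma_2^yv_0$. This colouring is
valid by \eqref{rules}. It has period $p^n$ in both directions if all the
sets $U_a$ are $\Gamma_n$-stable. Hence $\mathsf M$ halts.

Conversely, suppose that $\mathsf M$ halts, and take a colouring $c$ as
in Lemma~\ref{tiles}(2). Let $P\subset\Z^2$ be a finite set containing
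all points not coloured $*$, together with their neighbours. By
Lemma~\ref{tower}(2), the map $(x,y)\mapsto\sigma_1^x\sigma_2^y\Gamma_n$
is injective on $P$ for large $n$. Fix $v_0\in Z$. For $(x,y)\in P$, give
the orbit $\Gamma_n\sigma_1^x\sigma_2^yv_0$ the colour $c(x,y)$, and
colour the rest of $X$ by $*$. Then $v_0\in U_{c_0}$, and \eqref{rules}
follows from the validity of $c$ and Lemma~\ref{tiles}(1).

Thus the sentence holds if and only if $\mathsf M$ halts.
Lemma~\ref{parameters} completes the proof.
\end{proof}

\section{Adapted elliptic curves}
Let $\mathfrak d$ be the discriminant of $K/F$. For an elliptic curve
$E/F$, let $\nu(E)$ be the number of primes of $F$ that are inert in $K$
and divide the conductor of $E$ to an odd power.

\begin{definition}
An elliptic curve $E/F$ is \emph{adapted} if the following conditions
hold.
\begin{enumerate}
\item[(A1)] $E$ is modular and has no complex multiplication.
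\item[(A2)] $E$ has good reduction at the primes dividing $p\mathfrak d$.
At each prime of $F$ above $p$, the reduction is ordinary and its number
of rational points is prime to $p$.
\item[(A3)] The integer $[F:\Q]+\nu(E)$ is odd.
\item[(A4)] The image of $\Gal(\overline\Q/L)$ in $\operatorname{Aut}E[p]$
contains $\SL_2(\F_p)$.
\end{enumerate}
\end{definition}

\subsection{Existence}
\begin{lemma}\label{existence}
There is an adapted elliptic curve over $F$.
\end{lemma}
\begin{proof}
We use Deuring's theorem that every integer $a$ with $|a|\le2\sqrt\ell$
is the trace of Frobenius of an elliptic curve over the prime field
$\F_\ell$; see \cite[Theorem~4.1]{Wat}. Choose distinct primes
$\mathfrak a,\mathfrak b,\mathfrak c$ of $F$ not dividing
$6p\mathfrak d$, such that $\mathfrak a$ has prime norm $\ell>p^2$,
$\mathfrak b$ splits in $K$, and $\mathfrak c$ is inert in $K$. For each
prime $\fl\mid6p\mathfrak d\mathfrak a\mathfrak b\mathfrak c$, prescribe
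a curve $E_\fl/F_\fl$ as follows.
\begin{itemize}
\item For $\fl\mid6p\mathfrak d$, require good reduction, with the extra
conditions of (A2) if $\fl\mid p$. These can be met. Ordinary curves
exist over every finite field, and since $p$ is odd, such a curve and its
quadratic twist cannot both have trace congruent to $1$ modulo $p$.
\item At $\mathfrak a$, require good reduction with a trace $a$ for which
$T^2-aT+\ell$ is irreducible modulo $p$. Such a residue class $a$ exists,
and it has a representative with $|a|<p<2\sqrt\ell$.
\item At $\mathfrak b$, take a Tate curve whose parameter has valuation
one.
\item At $\mathfrak c$, take a Tate curve if $[F:\Q]$ is even, and a
curve with good reduction otherwise.
\end{itemize}
These conditions are open in the Weierstrass coefficients. We may
therefore assume that $j(E_\fl)\ne0,1728$. Every element of $F_\fl$
sufficiently close to $j(E_\fl)$ is then the $j$-invariant of a curve
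satisfying the same condition.

By strong approximation, there are infinitely many $j\in F$, different
from $0$ and $1728$, that lie in all these neighbourhoods and are
integral at all other primes. Over a totally real field, the elliptic
curves that are not modular have only finitely many $j$-invariants
\cite[Theorem~5]{FLS}. Choose $j$ outside this finite set. Any two curves
with invariant $j$ over the same field are quadratic twists of each
other. By weak approximation for the twisting parameter, there is thus a
modular curve $E/F$ with invariant $j$ that satisfies all the prescribed
conditions.

The curve has no complex multiplication, because $j$ is not integral.
This gives (A1) and (A2). At every prime not dividing
$6p\mathfrak d\mathfrak a\mathfrak b\mathfrak c$, the reduction is
potentially good and the residue characteristic is at least five. The
conductor exponent there is $0$ or $2$. Only $\mathfrak c$ can contribute
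to $\nu(E)$, and (A3) follows.

The condition at $\mathfrak a$ makes $E[p]$ irreducible under
$\Gal(\overline\Q/F)$. Inertia at $\mathfrak b$ contains an element acting
on $E[p]$ as a transvection. This element fixes $L$, since $L/F$ is
unramified at $\mathfrak b$. The image of $\Gal(\overline\Q/L)$ is normal
in the image of $\Gal(\overline\Q/F)$. By irreducibility, it contains two
transvections with different fixed lines. These generate $\SL_2(\F_p)$,
which proves (A4).
\end{proof}

\subsection{Growth of the Mordell--Weil group}
We need the following known results. For a character $\chi$ of $\Gamma$
of finite order, let $K_\chi$ be the fixed field of its kernel.

\begin{theorem}\label{cm}
Let $E/F$ be a modular elliptic curve without complex multiplication.
Suppose that its conductor is prime to $\fp\mathfrak d$ and that
$[F:\Q]+\nu(E)$ is odd.
\begin{enumerate}
\item For infinitely many characters $\chi$ of $\Gamma$ of finite order,
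the function $L(E/K,\chi,s)$ has a simple zero at $s=1$.
\item For each such $\chi$, the $\chi$-eigenspace of
$E(K_\chi)\otimes\mathbb C$ has dimension one, and the $\chi$-part of the
Tate--Shafarevich group of $E/K_\chi$ is finite.
\end{enumerate}
\end{theorem}

Part (1) is the theorem of Cornut and Vatsal \cite[Theorem~1.5]{CV},
applied to the trivial character of the torsion subgroup of
$\Gal(K[\fp^\infty]/K)$. The parity assumption places us in their
indefinite case. For (2), the Gross--Zagier formula
\cite[Theorem~1.2]{YZZ} gives a CM point whose $\chi$-component is not
torsion, and the conclusion is then \cite[Theorem~3.2]{Nek}.

From now on, fix an adapted curve $E$, and put
\[
 M=E(L)\otimes\Q_p/\Z_p,\qquad W=E(L)/pE(L).
\]
By (A4) we have $E(L)[p]=0$. Hence $R\mapsto R\otimes p^{-1}$ identifies
$W$ with $M[p]$. For the same reason, the maps $E(K_n)/pE(K_n)\to W$ are
injective.

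\begin{proposition}\label{growth}
The ranks of the groups $E(K_n)$ are unbounded. The module $M$ is
cofinitely generated, of corank at most one.
\end{proposition}
\begin{proof}
The first assertion follows from Theorem~\ref{cm}. Let $\Sel_n$ be the
$p^\infty$-Selmer group of $E/K_n$, and put
$\Sel_\infty=\varinjlim\Sel_n$. The curve has good ordinary reduction at
all primes above $p$. Mazur's control theorem, which holds for every
$\Z_p$-extension \cite[Theorem~4.1]{Gre}, says that
$\Sel_n\to\Sel_\infty^{\Gamma_n}$ has finite kernel and cokernel. The case
$n=0$ and Nakayama's lemma show that $\Sel_\infty$ is cofinitely
generated.

Let $d$ be its corank. Every character of $\Gamma/\Gamma_n$ occurs at
least $d$ times in
$(\Sel_\infty^\vee)_{\Gamma_n}\otimes\overline\Q_p$, and hence in
$\Sel_n^\vee\otimes\overline\Q_p$. By Theorem~\ref{cm}(2), for suitable
$n$ some character occurs there exactly once. Thus $d\le1$. The Kummer
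map embeds $M$ in $\Sel_\infty$.
\end{proof}

\section{Two localizations of the Mordell--Weil group}
\subsection{Unramified primes above $p$}
Let $\fq$ be $\fq_1$ or $\fq_2$, with uniformizer $\pi\in K$. For
$N\ge1$, let $G_N\subseteq E(L)$ be the subgroup of points that reduce to
the origin modulo $\pi^N$ at every place above $\fq$.

\begin{proposition}\label{rigidity}
The module $M$ has corank one. For sufficiently large $N$, the image of
$G_N$ in $W$ is finite.
\end{proposition}
\begin{proof}
Let $\CA_n=\CO_{K_n}\otimes_{\CO_K}\CO_{K_\fq}$ be the product of the
completed valuation rings of $K_n$ above $\fq$, and put
$\CA=\bigcup_n\CA_n$. Each $\CA_n$ is a saturated $\Z_p$-submodule of
$\CA$, free of finite rank. The logarithms of $E$ at the places above
$\fq$ give a $\Gamma$-equivariant homomorphism
$\log:E(L)\to\CA\otimes\Q_p$. Its kernel is the torsion subgroup.

We first bound the denominators of its values. Since $\fq$ lies over a
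split prime, (A2) shows that the reduced curve has no point of order $p$
over $\CO_K/\fq$. It then has none over any finite $p$-extension of that
field, because a $p$-group acting on a nonzero $\F_p$-vector space has a
nonzero fixed vector. Thus every point of $E(L)$ has a multiple of index
prime to $p$ that lies in $G_1$. All completions of the fields $K_n$
above $\fq$ have the same ramification index $e$ over $\Q_p$. The formal
logarithm on their maximal ideals is therefore uniformly bounded. So
there is $c\ge0$ such that $\CL=p^c\log$ takes values in $\CA$. Moreover,
\begin{equation}\label{deep}
 \CL(G_{em})\subseteq p^m\CA\qquad(m\ge1),
\end{equation}
since $em>e/(p-1)$; see \cite[Chapter~IV, Section~6]{Sil}.

Let $d_n$ be the dimension of the $\Q_p$-span of $\CL(E(K_n))$. We claim
that $d_n$ is unbounded. Otherwise the span of $\CL(E(L))$ is
finite-dimensional. Each vector has an open stabilizer, so some
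$\Gamma_m$ acts trivially on this span. Then $\gamma R-R$ is torsion for
all $R\in E(L)$ and $\gamma\in\Gamma_m$. It follows that
$E(L)\otimes\Q=E(K_m)\otimes\Q$, contrary to Proposition~\ref{growth}.

Let $M_0$ be the kernel of the map $M\to\CA\otimes\Q_p/\Z_p$ induced by
$\CL$. As $\CA_n$ is saturated in $\CA$, the image of
$E(K_n)\otimes\Q_p/\Z_p$ under this map is isomorphic to
$(\Q_p/\Z_p)^{d_n}$. By Lemma~\ref{modules}(1), the quotient $M/M_0$ has
positive corank. Proposition~\ref{growth} now shows that $M$ has corank
one and $M_0$ has corank zero.

Choose $\mu$ such that $(p^\mu M_0)[p]$ is finite. Let $N\ge e(\mu+1)$
and $R\in G_N$. By \eqref{deep}, we have $R\otimes p^{-\mu-1}\in M_0$.
Hence $R\otimes p^{-1}$ lies in the finite group $(p^\mu M_0)[p]$.
\end{proof}

\subsection{A totally split prime}
Let $\fr\nmid p$ be a prime of $K$ that splits completely in $L$ and at
which $E$ has good reduction $\widetilde E$. Write $k$ and $X$ as before,
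and let $C(X,\F_p)$ be the module of locally constant functions. It is
isomorphic to $\Omega^\vee$. A homomorphism
$\lambda:\widetilde E(k)\to\F_p$ defines a homomorphism
\[
 \rho:E(L)\longrightarrow C(X,\F_p),\qquad
 \rho(R)(v)=\lambda(\red_vR).
\]
It factors through $W$. Since $\Gamma$ acts trivially on $k$, we have
$\rho(\gamma R)(\gamma v)=\rho(R)(v)$. In particular,
\begin{equation}\label{equivariant}
 \rho(R)=\one_U\quad\Longrightarrow\quad\rho(\gamma R)=\one_{\gamma U}
 \qquad(\gamma\in\Gamma).
\end{equation}

\begin{proposition}\label{surjective}
One can choose $\fr$ and $\lambda$ so that $\rho$ is surjective.
\end{proposition}
\begin{proof}
By Proposition~\ref{rigidity} and Lemma~\ref{modules}(2), the submodule
$W_0=\bigcap_iT^iW$ is isomorphic to $\Omega^\vee$. Let $R_0\in E(K_n)$
represent a generator of $W_0^\Gamma$. It suffices to arrange that
$\rho(R_0)\ne0$. Indeed, $\rho$ is then injective on $W_0$. Its image is
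an infinite submodule of $C(X,\F_p)$, and so is the whole module.

The element $\tau$ acts on $E(L)$ and normalizes $\Gamma$. It therefore
preserves $W_0$ and $W_0^\Gamma$. Hence, for some
$\varepsilon\in\{\pm1\}$,
\begin{equation}\label{eigen}
 \tau R_0\equiv\varepsilon R_0,\qquad
 \gamma R_0\equiv R_0\quad(\gamma\in\Gamma)\pmod{pE(K_n)}.
\end{equation}
Choose $Q\in E(\overline\Q)$ with $pQ=R_0$, and put $H=K_n(E[p])$ and
$H'=H(Q)$. Both fields are Galois over $F$, the second by \eqref{eigen}.
Consider the homomorphism
\[
 \kappa:\Gal(H'/H)\longrightarrow E[p],\qquad \kappa(g)=gQ-Q.
\]
By (A4), the group $\Gal(H/K_n)$ contains the central element $-1$, so
$H^1(\Gal(H/K_n),E[p])=0$. Since $R_0\notin pE(K_n)$, it follows that
$\kappa\ne0$. The image of $\kappa$ is stable under $\Gal(H/K_n)$, so
(A4) shows that $\kappa$ is surjective.

From \eqref{eigen} we obtain
$\kappa(\tau g\tau)=\varepsilon\tau\kappa(g)$, and thus
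\[
 \kappa\bigl((\tau g)^2\bigr)=(1+\varepsilon\tau)\kappa(g).
\]
By the Weil pairing, $\tau$ has eigenvalues $1$ and $-1$ on $E[p]$. We can
therefore choose $g$ for which the right side is nonzero.

By Chebotarev's theorem, there is a prime $w$ of $H'$ with Frobenius
element $\tau g$ over $F$. We may assume that the prime $\fr_0$ of $F$
below it is unramified in $H'$, is prime to $p$, and is a prime of good
reduction. Then $\fr_0$ is inert in $K$. By Lemma~\ref{tower}(1), the
prime $\fr=\fr_0\CO_K$ splits completely in $L$. The Frobenius element of
$w$ over $K$ is $(\tau g)^2$, which fixes $H$ and moves $Q$. Hence $w$
embeds $H$ in $K_\fr$, and no point of $Q+E[p]$ is defined over $K_\fr$.
In other words, $R_0\notin pE(K_\fr)$ under this embedding.

Let $v\in X$ agree with $w$ on $K_n$. The kernel of reduction on
$E(K_\fr)$ is $p$-divisible, so $\red_vR_0\notin p\widetilde E(k)$. Choose
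$\lambda$ with $\lambda(\red_vR_0)\ne0$.
\end{proof}

\section{Completion of the main theorem}
Fix $\fr$ and $\lambda$ as in Proposition~\ref{surjective}. Choose a
Weierstrass equation for $E$ over $K$ with good reduction at $\fq_1$,
$\fq_2$ and $\fr$. We describe points of $E(L)$ by homogeneous
coordinates. For each of these three primes $\fl$, every point has
coordinates in $\CO_\fl$ that generate the unit ideal, because the rings
$\CO_\fl\cap K_n$ are principal.

\begin{proof}[Proof of Theorem~\ref{shifts}]
Let $\fq$ be $\fq_1$ or $\fq_2$, with Frobenius element $\sigma$ and
uniformizer $\pi$. By Proposition~\ref{rigidity}, we can fix $N$ such that
$\rho(G_N)$ is finite. Fix $m$ such that every function in $\rho(G_N)$ is
$\Gamma_m$-invariant. Choose a partition $X=Y_1\sqcup Y_2$ into clopen
sets, each of which meets every $\Gamma_m$-orbit. For example, let $Y_1$
consist of one $\Gamma_{m+1}$-orbit from each $\Gamma_m$-orbit.

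We use two certificates. The first is the relation $\rho(R)=\one_U$. Let
$u$ represent $U$. The relation holds if and only if $R$ has coordinates
$(x_0:x_1:x_2)$ in $\CO_\fr$ such that, at every $v\in X$, the triple
$(\bar x_0(v),\bar x_1(v),\bar x_2(v))$ is nonzero and defines a point at
which $\lambda$ takes the value $\bar u(v)\in\{0,1\}$. This is
diophantine by Lemma~\ref{pointwise}.

The second certificate, written $\Phi(R,R')$, says that $R$ and $R'$ have
coordinates $(x_0:x_1:x_2)$ and $(x_0':x_1':x_2')$ in $\CO_\fq$ such that
the $x_i$ generate the unit ideal and
\[
 x_i'\equiv\sigma x_i\pmod{\pi^N\CO_\fq}\qquad(i=0,1,2).
\]
It is diophantine by Lemmas~\ref{semilocal} and~\ref{frobenius}. Clearly
$\Phi(R,\sigma R)$ holds for every $R$. Conversely, $\Phi(R,R')$ implies
that $R'$ and $\sigma R$ have the same reduction modulo $\pi^N$ at every
place above $\fq$. Thus it implies $R'-\sigma R\in G_N$.

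We claim that $U'=\sigma U$ if and only if there are points
$R_1,R_1',R_2,R_2'\in E(L)$ such that
\begin{equation}\label{definition}
 \rho(R_i)=\one_{U\cap Y_i},\qquad
 \rho(R_i')=\one_{U'\cap\sigma Y_i},\qquad
 \Phi(R_i,R_i')\qquad(i=1,2).
\end{equation}
The four sets $Y_i$ and $\sigma Y_i$ are fixed, so this condition is
diophantine.

If $U'=\sigma U$, choose the points $R_i$ by the surjectivity of $\rho$,
and put $R_i'=\sigma R_i$. Then \eqref{definition} follows from
\eqref{equivariant}.

Conversely, suppose that \eqref{definition} holds. By
\eqref{equivariant},
\[
 \one_{U'\cap\sigma Y_i}-\one_{\sigma(U\cap Y_i)}
 =\rho(R_i'-\sigma R_i)\in\rho(G_N).
\]
This function is therefore $\Gamma_m$-invariant. It vanishes on
$\sigma Y_{3-i}$, which meets every $\Gamma_m$-orbit, so it is zero. Hence
$U'\cap\sigma Y_i=\sigma U\cap\sigma Y_i$ for $i=1,2$, and $U'=\sigma U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
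Theorem~\ref{shifts} supplies the hypothesis of
Proposition~\ref{tiling}.
\end{proof}

\section{Applications}
\begin{proof}[Proof of Corollary~\ref{subfields}]
Fix a basis of $L$ over $L_0$. Expanding the unknowns in this basis turns
a polynomial equation over $L$ with integer coefficients into a system
over $L_0$. The only parameters are the coordinates of $1$ and the
structure constants of the basis. By Lemma~\ref{parameters}, an algorithm
for $L_0$ would give one for $L$, contrary to Theorem~\ref{main}.

For the second assertion, weak approximation provides a totally real
cubic field $F$ and an imaginary quadratic field, in both of which $p$
splits completely. Their compositum $K$ is a sextic CM field that
satisfies the hypotheses of Theorem~\ref{main}.
\end{proof}

In particular, the problem is undecidable over the fixed field of $\tau$
in $L$. This is an infinite algebraic extension of $\Q$ with a real
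embedding.

\begin{remark}
Each of the two translations comes from a prime above $p$ that is
unramified in the tower. This is why we need $[F:\Q]\ge3$. The argument
does not cover cyclotomic $\Z_p$-extensions, or the anticyclotomic
$\Z_p$-extension of an imaginary quadratic field. It also leaves open
whether $\Z$ is diophantine over the fields of Theorem~\ref{main}.
\end{remark}

\end{document}
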